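# Packet Scheduling with Deadlines: Tight Bounds for Every Lookahead, and Ratios Below e/(e−1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study online scheduling of weighted unit packets with deadlines. For 2-bounded instances we determine the optimal deterministic and randomized competitive ratios for every lookahead $\ell$. For unrestricted instances we give a randomized $1.434$-competitive algorithm without lookahead, improving the bound $e/(e-1)\approx1.582$. We also give a deterministic algorithm for unrestricted instances whose ratio tends to $e/2\approx1.359$ as $\ell\to\infty$. In particular, a constant lookahead beats the golden ratio.

## 1. Introduction

An instance is a finite set of packets. Packet $p$ has a weight $w_p\ge0$ and a *window* $[r_p,d_p]$ of positive integer slots. One packet can be sent per slot, within its window, and the goal is to maximize the total weight sent. An instance is *$s$-bounded* if every window has at most $s$ slots.

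An online algorithm with *lookahead* $\ell\ge0$ knows at time $t$ all packets released by time $t+\ell$. It is *$R$-competitive* if its expected gain is at least $\mathrm{OPT}/R$ on every instance. Thus the adversary is oblivious.

### Previous results

Böhm, Chrobak, Jeż, Li, Sgall and Veselý [2] gave a deterministic $\phi$-competitive algorithm for 4-bounded instances, where $\phi\approx1.618$. Veselý, Chrobak, Jeż and Sgall [12] extended this ratio to all instances. Without lookahead it is optimal, even for 2-bounded instances [1, 4, 6].

For 2-bounded instances with $\ell=1$, the paper [2] proved an upper bound of $1.303$ and a lower bound of $(1+\sqrt{17})/4\approx1.281$. Kobayashi [9] matched the lower bound. The journal version of [2] extends the lower bound to every $\ell$. To our knowledge, matching algorithms were known only for $\ell=0$ [8] and $\ell=1$. We also know of no earlier deterministic ratio below $\phi$ for unrestricted instances with constant lookahead.

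For randomized algorithms without lookahead, the best known ratio was $e/(e-1)$ [3, 7], or $1/(1-(1-1/s)^s)$ on $s$-bounded instances [7]. The lower bound is $5/4$ [4], which is tight for $s=2$ [3]. See [11] for a survey.

### New results

**Theorem 1.** Let $\ell\ge0$ and $k=\ell+1$. On 2-bounded instances with lookahead $\ell$:

- (a) the optimal deterministic competitive ratio is $R_k=\dfrac{1+\sqrt{1+4k^2}}{2k}$;
- (b) the optimal randomized competitive ratio is $1+\dfrac1{4k}$.

The upper bound in (a) is new for $\ell\ge2$, and that in (b) for $\ell\ge1$.

**Theorem 2.** There is a randomized algorithm without lookahead whose competitive ratio on all instances is at most $e^{9/25}<1.434$.

This also improves the previous $s$-bounded ratio for every $s\ge4$. For $s=4$ that ratio was $256/175\approx1.463$.

**Theorem 3.** There is a deterministic algorithm with lookahead $\ell$ whose competitive ratio on all instances is at most $e/2+O(\sqrt{\log\ell/\ell})$.

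Theorems 2 and 3 are not claimed to be tight.

Besides textbook facts, the proofs use one external result: the online correlated selection theorem of Gao et al. [5], stated in Section 4. We also use the standard *earliest-deadline fact*. For unit jobs and any set of usable slots, always running an available job with the earliest deadline maximizes the number of jobs run.

## 2. The peeling process

All our algorithms run the following online bookkeeping process. It does not depend on which packets are actually sent.

At time $t$ there is a *cell* for each slot $\tau\ge t$. A cell holds either a packet, whose current *value* is at most its weight, or a blank of value $0$. Initially all cells are blank. Step $t$ has two parts.

**Insertion.** Take the packets released at time $t$ one at a time. Give $p$ the value $w_p$ and carry it through the cells $d_p,d_p-1,\dots,t$. Whenever the carried item has larger value than the item in the cell, swap them. Discard the item carried past cell $t$.

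**Peeling.** Let $Q_\tau$ be the value in cell $\tau$, and put
$$m_t=\max_\tau Q_\tau,\qquad M_\tau=\max(0,Q_t,\dots,Q_{\tau-1}).$$
Simultaneously lower each $Q_\tau$ to $\min(Q_\tau,M_\tau)$. Then discard cell $t$.

If this peeling lowers the value of $p$ from $q$ to $q'$, put $I_{pt}=(q',q]$. Otherwise put $I_{pt}=\emptyset$.

**Lemma 4.**

- (a) $I_{pt}$ is nonempty only if $t\in[r_p,d_p]$. For fixed $p$, these intervals are disjoint subsets of $(0,w_p]$, and later ones lie below earlier ones.
- (b) For fixed $t$, the nonempty intervals $I_{pt}$ partition $(0,m_t]$.
- (c) $\mathrm{OPT}\le\sum_t m_t$.

*Proof.* Packets only move to earlier cells and their values only decrease, which gives (a). The interval peeled in cell $\tau$ is $(M_\tau,M_{\tau+1}]$, which gives (b).

For (c), fix $\theta>0$ and call a packet *heavy* if its weight is at least $\theta$. Let $F$ be the set of cells of value at least $\theta$. It evolves as follows.

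- Inserting a packet that is not heavy leaves $F$ unchanged.
- Inserting a heavy packet $p$ adds the largest element of $[t,d_p]\setminus F$, if there is one.
- Peeling removes $\min F$ if $F\ne\emptyset$. This happens exactly when $m_t\ge\theta$.

Consider an unweighted instance with one available job of deadline $\tau$ for each $\tau\in F$, together with the heavy packets not yet inserted. Let $\nu$ be the maximum number of these jobs that can be run in the remaining slots.

If two available jobs have the same deadline $d$, lowering one deadline to $d-1$ does not change $\nu$. Indeed, the jobs are interchangeable and at most one uses slot $d$. A job whose deadline falls below $t$ can be deleted. Repeating this argument shows that insertion preserves $\nu$.

At the moment of peeling, the available jobs are exactly those of $F$. If $F=\emptyset$, passing to the next slot preserves $\nu$. Otherwise $\nu$ drops by exactly one, by the earliest-deadline fact.

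Eventually $\nu=0$, so its initial value is $|\{t:m_t\ge\theta\}|$. This number therefore bounds the number of heavy packets in any schedule. Integrating over $\theta$ gives (c). ∎

## 3. Two-bounded instances: proof of Theorem 1

### 3.1 Reduction to omitting one term of a sequence

Let $b_t$ be the weight of a heaviest packet with window $[t,t+1]$. Let $a_t$ be the weight of a heaviest *other* packet released at $t$. Missing packets are dummies of weight $0$.

Let $q_t$ be the value in cell $t+1$ after step $t$, with $q_0=0$. After the insertions at time $t$, cells $t$ and $t+1$ have values $\max(q_{t-1},a_t)$ and $b_t$. Hence
$$m_t=\max\{\max(q_{t-1},a_t),\,b_t\},\qquad q_t=\min\{\max(q_{t-1},a_t),\,b_t\}.$$
Related increments of partial optima appear in [9].

Start a new *segment* at every time $t$ with $a_t\ge q_{t-1}$. All segments are finite, because eventually $q_t=0$. For a segment $[t+1,t+n]$, put
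$$x_0=a_{t+1},\qquad x_i=b_{t+i}\quad(1\le i\le n),\qquad S_j=\sum_{i=0}^jx_i,\qquad x_*=\min_i x_i.$$
By induction, $q_{t+i}=\min(x_0,\dots,x_i)$ and $m_{t+1}+\dots+m_{t+i}=S_i-q_{t+i}$. So the segment contributes $S_n-x_*$ to $\sum m_t$.

For any index $J$, we can send all of these $n+1$ packets except $x_J$ within the segment. Send $x_i$ at time $t+i+1$ if $i<J$, and at time $t+i$ if $i>J$.

Whether $J=i$ need not be decided before time $t+i+1$, which we call *stage $i$*. The lookahead then reaches time $t+i+k$. So at stage $i$:

- if $i+k\le n$, we know $x_0,\dots,x_{i+k}$;
- if $i+k>n$, we know $n$ and the whole sequence.

By Lemma 4(c), a rule for choosing $J$ gives an $R$-competitive algorithm if, in every segment,
$$R\,(S_n-\mathbb E[x_J])\ge S_n-x_*.\tag{1}$$

If $n<k$, we omit a smallest term, and (1) holds. From now on assume $n\ge k$, and let
$$\mu=\min(x_{n-k+1},\dots,x_n).$$
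If no term has been chosen before stage $n-k+1$, we omit a term of weight $\mu$ among the last $k$. We call this the *default*.

### 3.2 The deterministic rule

Write $R=R_k$ and $\gamma=1-1/R$. From $R-1/R=1/k$ we get
$$\gamma=\frac1{k(R+1)},\qquad k(R-1)=\frac R{R+1}<1,\qquad kR^2=k+R.\tag{2}$$

**Rule.** Omit $x_i$ at the first stage $i\le n-k$ at which $x_i\le\gamma S_{i+k}$. If there is no such stage, use the default.

**Lemma 5.** Let $n=z+k$ with $z\ge0$. Suppose that nonnegative numbers $x_0,\dots,x_n$ satisfy
$$x_i\ge\gamma S_{i+k}\quad(0\le i\le z),\qquad x_i\ge1\quad(z<i\le n).\tag{3}$$
Then $RS_n+S_k\ge R/\gamma$.

*Proof.* This is immediate if $\gamma S_n\ge1$. Otherwise, replacing every $x_i$ by $\min(x_i,1)$ preserves (3) and increases no partial sum. So assume that all $x_i\le1$, with equality for $i>z$. Then $S_n=S_z+k$, and by (2) the claim becomes
$$RS_z+S_k\ge k+R.\tag{4}$$

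*Case $z\le k$.* Here $S_{i+k}=S_z+i+k-z$ for $0\le i\le z$. Thus (4) says that $S_z\ge U$, where $U=(R+z)/(R+1)$. Summing (3) over $i\le z$ gives
$$S_z\ge\gamma(z+1)(S_z+k-z/2).$$
The function $X\mapsto X/(X+k-z/2)$ is strictly increasing for $X\ge0$. It therefore suffices to show that
$$U\le\gamma(z+1)(U+k-z/2).$$
By (2), this is equivalent to $k(R-1)\le(z+1)(U-z/2)$. After multiplication by $R+1$, it becomes
$$0\le z\Big(R-\frac{(z+1)(R-1)}2\Big).$$
This holds because $(z+1)/2\le k$ and $k(R-1)<1$.

*Case $z>k$.* Put $v=z-k$, $A=S_k$ and $\Delta=\sum_{i>k}(1-x_i)$. Then $S_{k+i}\ge A+i-\Delta$ for $1\le i\le z$. Summing (3) over $0\le i\le k$ gives
$$k(R+1)A\ge(k+1)A+\frac{k(k+1)}2-k\Delta.$$
Since $kR-1=k/R$, this means
$$A\ge R\Big(\frac{k+1}2-\Delta\Big).\tag{5}$$
Summing (3) over $k<i\le k+v$ gives
$$k(R+1)(v-\Delta)\ge v\Big(A+k+\frac{v+1}2-\Delta\Big).$$
Substituting (5), and then using $kR-1<k$, we obtain
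$$(R+1)(k-v)\Delta\ \le\ \frac v2\big(R(k-1)-v-1\big)\ <\ \frac v2(k-v).\tag{6}$$

Thus $v=k$ is impossible. So is $v>k$, because deleting the first $v-k$ terms would give a sequence satisfying the same assumptions with $v=k$.

Hence $v<k$, and (6) gives $\Delta<v/(2R+2)$. In particular $(R+2)\Delta\le v$. Now (5) yields
$$RS_z+S_k=(R+1)A+R(v-\Delta)\ge R\Big(\frac{(R+1)(k+1)}2+v-(R+2)\Delta\Big)\ge R(k+1),$$
which implies (4). ∎

We now check (1). If the rule omits a term at a stage $i\le n-k$, it gains at least $(1-\gamma)S_n=S_n/R$. If it uses the default and $\mu=x_*$, then (1) is trivial.

In the remaining case $\mu>x_*$, and $x_i>\gamma S_{i+k}$ for all $i\le n-k$. Hence $x_*\ge\gamma S_k$. Lemma 5, applied to the sequence divided by $\mu$, gives
$$(R-1)S_n+x_*\ge\gamma(RS_n+S_k)\ge R\mu.$$
This is (1), and the upper bound in Theorem 1(a) follows.

### 3.3 The randomized rule

Let $g=1/(4k+1)$. For $0\le j\le n$, put
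$$\nu_j=\min\{x_i:\max(0,j-k)\le i\le j\},\qquad \pi_j=g\,x_j/\nu_j,$$
with $\pi_j=1$ if $\nu_j=0$.

**Rule.** Draw $U$ uniformly from $(0,1]$. For the first $j$ with $\pi_0+\dots+\pi_j\ge U$, omit a term attaining the minimum that defines $\nu_j$. If there is no such $j$, use the default.

The decision associated with $j$ can be made at stage $\max(0,j-k)$, so the rule is online. Let $\pi$ be the probability of the default. Then $\mathbb E[x_J]\le gS_n+\pi\mu$. We claim that
$$\pi\mu\le(1-g)x_*.\tag{7}$$
This gives (1) with ratio $1/(1-g)=1+1/(4k)$.

To prove (7), assume $\pi>0$. Then all terms are positive, $\pi=1-\sum_j\pi_j$, and $\pi_0=g$. This settles the case $\mu=x_*$.

Otherwise $x_*=x_h$ for some $h\le n-k$. For each $j\in\{h+1,\dots,h+k\}$, consider the sequence
$$u_0=x_h,\quad u_1=x_j,\quad u_2=x_{j+k},\quad u_3=x_{j+2k},\quad\dots,\quad u_r,$$
which ends at one of the last $k$ terms. For $i\ge1$, the value $\pi_{j+(i-1)k}$ is at least $g\,u_i/u_{i-1}$. Since $X\ge4(1-1/X)$ for $X>0$, and $u_0\le u_{i-1}$, we have
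$$\frac{u_i}{u_{i-1}}\ge4\Big(1-\frac{u_{i-1}}{u_i}\Big)^+\ge4u_0\Big(\frac1{u_{i-1}}-\frac1{u_i}\Big).$$
By telescoping and $u_r\ge\mu$, this sequence contributes at least $4g(1-x_*/\mu)$ to $\sum\pi_j$. The $k$ sequences use disjoint sets of indices greater than $h$. As $4kg=1-g$, we conclude that
$$\pi\le1-g-4kg(1-x_*/\mu)=(1-g)x_*/\mu.$$
This proves (7).

### 3.4 Lower bounds

The deterministic bound is from the journal version of [2], and we include a proof for completeness. The randomized bound adapts the argument of Chin and Fung [4] to the same instances.

Given weights $1=w_0<w_1<\cdots$, *phase $i$* consists of:

- one packet of weight $w_i$ with window $\{ik+1\}$;
- for each $t=ik+1,\dots,ik+k$, one packet of weight $w_{i+1}$ with window $[t,t+1]$.

The algorithm *jumps* in phase $i$ if it sends a packet of weight $w_{i+1}$ at time $ik+1$. At that time it sees nothing released after phase $i$.

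**Deterministic algorithms.** Fix $1<c<R_k$. Write $W_j=w_1+\dots+w_j$, and define the weights by
$$k(c-1)W_{j+1}=(c+1)w_j-c\qquad(j\ge0).\tag{8}$$
The ratios $u_j=w_{j+1}/w_j$ satisfy $u_0=1/(k(c-1))$ and $u_j=C(1-1/u_{j-1})$, where $C=(c+1)u_0$.

The condition $c<R_k$ means $c+1<cu_0$. Hence $X^2-C(X-1)$ is negative at both $X=u_0$ and $X=c+1$. So the $u_j$ increase from $u_0>1$ to the larger root $u$, and $u>c+1$. Consequently
$$w_n/W_n\to1-1/u=u/C>k(c-1).$$

Release phases until the algorithm first jumps. If this happens in phase $j$, release nothing further. The algorithm gains at most $kW_{j+1}-w_j+1$, while $\mathrm{OPT}\ge kW_{j+1}+w_j$. By (8), the ratio is at least $c$.

If there is no jump in phases $0,\dots,n-1$, finish with one packet of weight $w_n$ and window $\{nk+1\}$. The ratio is at least $(kW_n+w_n)/(kW_n+1)$, which exceeds $c$ for large $n$.

**Randomized algorithms.** Let $w_i=2^i$, and let $\mathcal I_j$ consist of phases $0,\dots,j-1$. The probability $p_i$ of a jump in phase $i$ is the same for all $\mathcal I_j$ with $j>i$.

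If phase $i$ is not last, the expected gain in its $k$ slots is at most $2^i(2k-1+p_i)$. If it is last, the expected gain from time $ik+1$ onward is at most $2^i(2k+1-p_i)$. Also $\mathrm{OPT}(\mathcal I_j)\ge2k(2^j-1)+2^{j-1}$. Therefore
$$\sum_{j=1}^N2^{-j}\,\mathbb E[\mathrm{ALG}(\mathcal I_j)]\le2kN,\qquad \sum_{j=1}^N2^{-j}\,\mathrm{OPT}(\mathcal I_j)\ge\Big(2k+\frac12\Big)N-2k.$$
Letting $N\to\infty$ gives the bound $1+1/(4k)$. This completes the proof of Theorem 1. ∎

## 4. Unrestricted instances without lookahead

An *allocation* consists of masses $x_{pt}\ge0$, supported on $t\in[r_p,d_p]$, with $\sum_px_{pt}\le1$ for every $t$. Write $y_p=\sum_tx_{pt}$. The allocation is a *fractional schedule* if all $y_p\le1$.

### 4.1 An allocation lemma

**Lemma 6.** Let $P:[0,\infty)\to[0,\infty)$ be concave, nondecreasing and continuously differentiable, with $P(0)=0$. Let $0<B\le\infty$, and let $\sigma:[0,B)\to(0,1]$ be a continuously differentiable bijection with $f=-\sigma'>0$. Suppose that
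$$f(y)\exp\Big(\frac{\sigma(y)}{2f(y)}\Big)\le R\,P'(y)\qquad(0\le y<B).\tag{9}$$
Then a deterministic online algorithm without lookahead computes an allocation with all $y_p\le B$ and
$$\sum_pw_pP(y_p)\ge\mathrm{OPT}/R.$$

*Proof.* Run the peeling process. At time $t$, for each $p$ with $I_{pt}\ne\emptyset$, let
$$J_{pt}=\{y:w_p\sigma(y)\in I_{pt}\}=[\alpha_p,\beta_p),$$
where $\beta_p$ may be infinite. Allocate mass only to these packets, so as to maximize
$$G_t=\sum_pw_p\big(P(\alpha_p+x_{pt})-P(\alpha_p)\big)$$
subject to $0\le x_{pt}\le\beta_p-\alpha_p$ and $\sum_px_{pt}\le1$.

By Lemma 4(a), the intervals $J_{pt}$ of a fixed packet are disjoint subsets of $[0,B)$, and later ones lie above earlier ones. So $y_p\le B$, and the mass given to $p$ before time $t$ is at most $\alpha_p$. By concavity, step $t$ increases $\sum_pw_pP(y_p)$ by at least $G_t$. By Lemma 4(c), it remains to show that $RG_t\ge m_t$.

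Apply Lagrange duality to the constraint $\sum_px_{pt}\le1$, which is strictly satisfied at $x=0$. As $P'$ is nonincreasing, there is $\lambda\ge0$ with
$$G_t=\lambda+\sum_p\int_{J_{pt}}\big(w_pP'(y)-\lambda\big)^+dy.$$
Put $\zeta=2R\lambda$, substitute $q=w_p\sigma(y)$, and write $u=\sigma(y)/(2f(y))\ge0$. By (9),
$$R\int_{J_{pt}}(w_pP'-\lambda)^+dy=\int_{I_{pt}}\Big(\frac{RP'(y)}{f(y)}-\frac{u\zeta}q\Big)^+dq\ \ge\int_{I_{pt}}\Big(e^u-\frac{u\zeta}q\Big)^+dq.$$
Minimizing over $u\ge0$ shows that $(e^u-uv)^+\ge h(v)$, where
$$h(v)=\begin{cases}1,&0\le v\le1,\\ v(1-\ln v),&1\le v\le e,\\ 0,&v\ge e.\end{cases}$$
We have $0\le h\le1$ and
$$\int_0^\infty\big(1-h(\zeta/q)\big)\,dq=\zeta\Big(1-\int_1^e\frac{1-\ln v}v\,dv\Big)=\frac\zeta2.$$
The intervals $I_{pt}$ partition $(0,m_t]$ by Lemma 4(b). Hence
$$RG_t\ge\frac\zeta2+\int_0^{m_t}h(\zeta/q)\,dq\ge m_t.\qquad∎$$

**Corollary 7.** A fractional schedule of value $\sum_pw_py_p\ge(2/e)\,\mathrm{OPT}$ can be computed online without lookahead.

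*Proof.* Take $P(y)=y$, $B=1$ and $\sigma(y)=(1-\sqrt y)e^{\sqrt y}$. Then $f(y)=e^{\sqrt y}/2$, and the left side of (9) equals $e/2$. ∎

### 4.2 Proof of Theorem 2

**Online correlated selection** (Gao et al. [5, Theorem 6]). *Suppose that a fixed sequence of nonnegative mass vectors over a set of elements is revealed one round at a time, each vector summing to $1$. There is a randomized online algorithm that selects an element of positive mass in each round, such that an element of total mass $y$ is never selected with probability at most*
$$\exp\Big(-y-\frac{y^2}2-\frac{4-2\sqrt3}3\,y^3\Big).$$

Since $(4-2\sqrt3)/3>1/6$, such an element is selected with probability at least
$$P(y)=1-\exp(-y-y^2/2-y^3/6).$$
As in [5], we choose the masses with this guarantee as the objective. Compute the allocation of Lemma 6 for this $P$. Pad each round to total mass $1$ with a new dummy element, and run the selection algorithm. Send each packet when it is first selected.

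The allocation does not depend on the random choices, so the expected gain is at least $\sum_pw_pP(y_p)$. It remains to verify the hypotheses of Lemma 6 with $R=e^c$, where $c=9/25$.

Put $z=1+y$ and $\eta=1+y+y^2/2=(1+z^2)/2$. Then $P'=\eta(1-P)$ and $P''=(z-\eta^2)(1-P)\le0$, so $P$ is concave. Take $B=\infty$ and
$$\sigma(y)=(1-P(y))\,e^{\,c-c/z}.$$
Then $f=\kappa\sigma$, where $\kappa=\eta-c/z^2>0$, and $\sigma$ decreases from $1$ to $0$. Condition (9) becomes
$$\frac1{2\kappa}\le\frac cz+\ln\frac\eta\kappa.\tag{10}$$

Let $N=z^4+z^2$, so that $2z^2\eta=N$ and $2z^2\kappa=N-2c$. The inequality $\ln X\ge2(X-1)/(X+1)$ for $X\ge1$ gives $\ln(\eta/\kappa)\ge2c/(N-c)$. So (10) follows from
$$\frac{z^2}{N-2c}\le\frac cz+\frac{2c}{N-c}.$$
After multiplication by $(N-2c)/c$, this reads
$$z^3-\frac{25}9z^2+z+2\ \ge\ \frac{18}{25}\Big(\frac1z+\frac1{N-c}\Big).$$
We have $N-c\ge2z^3-c\ge\frac85z^3$. Multiplying by $9z^3$, it therefore suffices to prove
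$$9z^6-25z^5+9z^4+18z^3-6.48z^2-4.05\ge0.$$
In terms of $y\ge0$, the left side is exactly
$$0.47+6.04y-13.48y^2-16y^3+19y^4+29y^5+9y^6.$$
It is nonnegative by the sum of three AM–GM inequalities:
$$2.25y+2.25y+18y^4\ge13.5y^2,\qquad 1.5y+29y^5\ge13y^3,\qquad 0.25+9y^6\ge3y^3.$$
This proves Theorem 2. ∎

## 5. Deterministic rounding with lookahead: proof of Theorem 3

**Lemma 8.** Let $\beta>1$, and let $L\ge1$ and $M\ge2$ be integers. There is a deterministic algorithm with lookahead $4LM$ and competitive ratio at most
$$\frac e2\cdot\frac{\beta}{(1-\beta^{-L})(1-1/M)}.$$

*Proof.* Ignore packets of weight $0$, and round all other weights down to integer powers of $\beta$. We use the rounded weights throughout. *Class $w$* consists of the packets of weight $w$. Corollary 7 gives a fractional schedule $x$ of value $V\ge2\,\mathrm{OPT}/(e\beta)$, where $\mathrm{OPT}$ is the original optimum. The lookahead lets us compute $x$ for $4LM$ slots ahead.

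**Gaps and blocks.** Cut time into *frames* of $2LM$ slots, and cut each frame into $M$ pieces of $2L$ slots. In each frame, call a piece in which $x$ gains least the *gap*. Each gap consists of two *halves* of $L$ slots.

The maximal intervals outside the gaps are the *blocks*. At the start of a block, we know the whole block, its adjacent gaps, and $x$ on the block. If $V_D$ is the gain of $x$ in block $D$, then
$$\sum_DV_D\ge(1-1/M)V.\tag{11}$$

**Labelling a block $D$.** Consider the packets with positive mass in $D$. Call such a packet:

- *right* if its window contains the gap just after $D$;
- *left* if it is not right and its window contains the gap just before $D$;
- *local* otherwise.

The window of a local packet meets no other block.

A *group* consists of all right packets of one class, or all left packets of one class. Within a group, the windows restricted to $D$ are nested, since they are all suffixes or all prefixes of $D$.

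We bundle each nonempty group in the manner of Shmoys and Tardos [10]. List its packets from the largest restricted window to the smallest. Cut their masses in $D$ into consecutive *bundles* $C_1,\dots,C_r$, with total masses $0<|C_1|\le1$ and $|C_2|=\dots=|C_r|=1$. A packet may be split between bundles, in which case its shares of slots are split proportionally.

Let $w$ be the class of the group. For each $i<r$, create a *proxy* of weight $w|C_i|$. Its window is the intersection of the restricted windows in $C_i$. This contains the restricted window of every packet in $C_{i+1}$.

Give proxy $i$ the slot shares that $x$ gives to $C_{i+1}$, and let local packets keep their own shares. This is a fractional matching of proxies and local packets into $D$, of value
$$V_D-\sum_{\text{groups}}w|C_r|.\tag{12}$$
By integrality of bipartite matching, a maximum-weight integral matching has at least this value. Compute one, and *label* each matched slot with the class of its packet or proxy.

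**Sending packets.** To *serve* a class means to send its pending packet with the earliest deadline.

- In a labelled slot, serve the class of the label, if it has a pending packet.
- In a slot of a half-gap, serve the heaviest class that has a pending packet and has not yet been served in this half, if there is one.
- Otherwise stay idle.

Let $A$ be the total gain.

**Analysis.** Let $T_w$ be the set of slots in which class $w$ is served or has no pending packet. It contains every slot labelled $w$. On class $w$, the algorithm is exactly the earliest-deadline algorithm with usable slots $T_w$. So the number of class-$w$ packets sent is at least the size of any fractional matching of that class into $T_w$.

Call class $w$ *starved* in a half-gap $H$ if $T_w\cap H=\emptyset$. Suppose some class is starved in $H$, and let $w^*$ be the heaviest one. Then $L$ distinct heavier classes are served in $H$, so the gain in $H$ is at least
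$$w^*(\beta+\dots+\beta^L)=(\beta^L-1)\frac{w^*\beta}{\beta-1}.$$
The weights of the classes starved in $H$ sum to at most $w^*\beta/(\beta-1)$. Summed over all half-gaps, the starved weights therefore total at most $A/(\beta^L-1)$.

We now build a fractional matching of each class $w$ into $T_w$. In every block, do the following.

1. Assign each matched local packet to its matched slot.
2. If proxy $i$ is matched, assign the whole bundle $C_i$ to its slot.
3. Assign the last bundle $C_r$ of each group to one slot of $T_w$ in the adjacent half-gap, unless $w$ is starved there. Use the half just after the block for a right group, and the half just before it for a left group.

All these assignments respect the windows. Each half-gap receives at most one bundle per class. So, within a class, each slot receives mass at most $1$. A local packet is used at most once, and every other packet is used with at most its total mass in $x$. Hence these are valid fractional matchings.

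Steps 1 and 2 contribute at least (12) for each block. Step 3 restores the subtracted terms, except those of starved classes. Using (11), we get
$$A\ge(1-1/M)V-\frac A{\beta^L-1}.$$
Thus $A\ge(1-\beta^{-L})(1-1/M)V$, which proves the lemma. ∎

For large $\ell$, take
$$\beta=\exp\sqrt{\ln\ell/\ell},\qquad L=\big\lceil\sqrt{\ell\ln\ell}\,\big\rceil,\qquad M=\lfloor\ell/(4L)\rfloor.$$
Then $4LM\le\ell$ and $\beta^{-L}\le1/\ell$, and both $\beta-1$ and $1/M$ are $O(\sqrt{\log\ell/\ell})$. This proves Theorem 3. ∎

As an explicit, unoptimized example, $\beta=1.08$, $L=50$ and $M=14$ give a ratio below $1.616<\phi$ with lookahead $2800$, however long the packet windows are.
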